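\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{algorithm,algpseudocode,mdframed,hyperref}

\newcommand{\real}{\mathbb{R}}
\newcommand{\order}{\mathcal{O}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\fl}{\operatorname{fl}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\expect}{\mathbb{E}}
\newcommand{\set}[1]{\mathsf{#1}}
\renewcommand{\hat}[1]{\widehat{#1}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{inftheorem}{Informal Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newmdtheoremenv{question}{Question}
\numberwithin{equation}{section}

\title{Backward Stable Linear System Solvers\\ of Polylogarithmic Depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
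\maketitle

\begin{abstract}
Substitution solves a triangular system of order $n$ with a small componentwise backward error, but it needs order $n$ parallel steps.
Algorithms with $\order(\log^2 n)$ steps have been known since the 1970s.
Their backward error bounds grow with the condition number, and they are a standard example of a supposed trade-off between parallelism and stability.
We show that the loss of stability can be avoided.
A randomized algorithm, run entirely in working precision $u$, solves every nonsingular triangular system with componentwise backward error $\operatorname{poly}(n)\,u$ in $\order(\log n\cdot\log(1/u))$ parallel steps.
No assumption is made on the condition number.
A second algorithm of the same depth is normwise backward stable for general square systems.
Both rest on fixed-precision iterative refinement.
\end{abstract}

\section{Introduction}\label{sec:intro}

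Most direct methods for linear equations end by solving a triangular system
\begin{equation}\label{eq:tri}
  Lx=b\qquad\text{for $L\in\real^{n\times n}$ lower triangular and nonsingular, $b\in\real^n$.}
\end{equation}
The standard method is substitution.
In floating point arithmetic with unit roundoff $u$, it is \emph{componentwise backward stable} \cite[Thm.~8.5]{Hig02}: its output satisfies
\begin{equation}\label{eq:cbs}
  (L+\Delta L)\hat x=b\qquad\text{with}\qquad|\Delta L|\le c\,u\,|L|,
\end{equation}
where the inequality is entrywise and $c$ is a polynomial in $n$.
This holds however ill-conditioned $L$ may be.
That generality matters, since random triangular matrices have condition numbers exponential in $n$ \cite{VT98}.

The drawback of substitution is that it finds the unknowns one after another.
Its \emph{depth}, the number of steps needed with unlimited processors, is of order $n$.
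Much shallower algorithms exist:
\begin{itemize}
\item \textbf{Fan-in \cite{SB77}.}
Write $L^{-1}$ as a product of $n$ elementary matrices and multiply them along a binary tree.
The depth is $\order(\log^2n)$.
\item \textbf{Doubling \cite{BM75}.}
Invert the two diagonal blocks of $L$ recursively and at the same time, and then use
\begin{equation}\label{eq:doubling}
  \begin{bmatrix}L_{11}&0\\L_{21}&L_{22}\end{bmatrix}^{-1}
  =\begin{bmatrix}L_{11}^{-1}&0\\-L_{22}^{-1}L_{21}L_{11}^{-1}&L_{22}^{-1}\end{bmatrix}.
\end{equation}
The depth is again $\order(\log^2n)$.
\item \textbf{Methods for general matrices.}
Csanky's algorithm \cite{Csa76} has depth $\order(\log^2 n)$.
Newton's iteration for the inverse \cite{PR85,PS91} takes a number of matrix products that grows with the logarithm of the condition number $\kappa$.
\end{itemize}
None of these methods has a guarantee like \eqref{eq:cbs}.
What is known can be summarized as follows:
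\begin{itemize}
\item Sameh and Brent's backward error bound for fan-in is proportional to $\kappa^2u$ \cite{SB77}.
Higham \cite{Hig95} sharpened it and analyzed three other parallel triangular solvers.
All of his residual bounds depend on the conditioning of $L$.
With fast matrix multiplication, the error bound for doubling is of order $\kappa^{\order(\log n)}u$ \cite{DDH07}.
\item Parallel prefix evaluation of three-term recurrences, a special case of \eqref{eq:tri}, is unstable \cite{Mat95}.
Related issues arise today in the triangular inversions used by linear transformers \cite{SGM26}.
\item The stable sequential algorithms resist parallelization.
Gaussian elimination with pivoting is P-complete \cite{Vav89}, and so are the Householder and Givens methods \cite{LMM99}.
\end{itemize}
Demmel \cite{Dem92} gathered examples of this kind as evidence that parallelism must be paid for with stability, and Leoncini, Manzini, and Margara \cite{LMM99} describe this as a widespread belief.
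One can of course run a shallow algorithm in exact arithmetic, but the word length then grows at least linearly with $n$.
To our knowledge, the following question has remained open.

\begin{question}\label{q:main}
Can a linear system solver of polylogarithmic depth be backward stable on every input, using only the working precision?
For triangular systems, can it attain the componentwise guarantee \eqref{eq:cbs}?
\end{question}

We show that both answers are yes if the solver may use randomness.
Our contributions are these:
\begin{enumerate}
\item \textbf{Triangular systems.}
We introduce \emph{refined doubling} (Algorithm~\ref{alg:main}) and prove the following.
\begin{inftheorem}[Refined doubling is backward stable]
Every system \eqref{eq:tri} can be solved with the guarantee \eqref{eq:cbs} in depth $\order(\log n\cdot\log(1/u))$.
The algorithm succeeds with probability at least $3/4$ and can check its own answer.
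\end{inftheorem}
The precise statements are Theorem~\ref{thm:main} and Corollary~\ref{cor:solve}.
If the word length is $\order(\log n)$, then the depth is $\order(\log^2n)$ and the work is $\order(n^3)$, as for fan-in and plain doubling.
For any word length, these same costs give backward error $\operatorname{poly}(n)\,u^{0.99}$.
A blocked variant needs only about $n^2$ work and $\sqrt n$ depth.
\item \textbf{General systems.}
Theorem~\ref{thm:general} gives a solver of depth $\order(\log n\cdot\log(1/u))$ that is normwise backward stable for every square matrix.
\end{enumerate}
The results are theoretical.
The polynomial $c$ that we obtain in \eqref{eq:cbs} is of order $n^5\log^2n$, compared with $n$ for substitution, and we report no experiments.

\begin{algorithm}[t]
\caption{Refined doubling}\label{alg:main}
\begin{algorithmic}[1]
\Require Nonsingular lower triangular $L\in\real^{n\times n}$, perturbation level $\sigma$, iteration count $q$
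\Ensure Approximate inverse $\hat X$
\State $\hat T\gets L$, with each entry $L_{ab}$, $a>b$, multiplied by $1+\sigma\xi_{ab}$ \Comment{$\xi_{ab}$ iid uniform on $[-1,1]$}
\State $\hat X\gets\Call{Invert}{\{1,\ldots,n\}}$
\Procedure{Invert}{$\set I$}
  \State \textbf{if} $\set I=\{a\}$ \textbf{then return} $1/L_{aa}$
  \State Split $\set I$ into consecutive halves $\set I_1,\set I_2$; let $\hat T_{21}=\hat T(\set I_2,\set I_1)$ and $\hat T_{22}=\hat T(\set I_2,\set I_2)$
  \State $F\gets\Call{Invert}{\set I_1}$, \ $G\gets\Call{Invert}{\set I_2}$ \Comment{In parallel}
  \State $Y\gets0$
  \For{$k=0,1,\ldots,q-1$}
    \State $R\gets-\begin{bmatrix}\hat T_{21}&\hat T_{22}\end{bmatrix}\begin{bmatrix}F\\Y\end{bmatrix}$\label{line:res}
    \State $Y\gets Y+GR$\label{line:upd}
  \EndFor
  \State \textbf{return} $\begin{bmatrix}F&0\\Y&G\end{bmatrix}$
\EndProcedure
\end{algorithmic}
\end{algorithm}

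\subsection{Ideas and their sources}

Our starting point is Epperly's proof that iterative sketching is forward stable \cite{Epp24}.
That proof views a fast but inaccurate solver as the inner step of fixed-precision iterative refinement, and it measures errors in a norm adapted to that solver.
The rounding errors then fall into two groups.
Those proportional to the current error only slow the convergence slightly.
The others are no larger than a stable method would commit.
The approach was extended to backward stability in \cite{EMN24,EGN25}.
Refinement as a route to componentwise stability goes back to Skeel \cite{Ske80}; see also \cite[Ch.~12]{Hig02}.
All of these results assume that $u$ times some condition number is small.

To remove that assumption, we use a second known idea: spend part of the permitted backward error on a random perturbation of the input \cite{BGKS23,CDDR26}.
A small relative perturbation can leave the normwise condition number of $L$ exponentially large.
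It does, however, control the \emph{componentwise} condition number.
Cheung and Cucker \cite{CC15} proved this for Gaussian perturbations of sparse matrices, and our Lemma~\ref{lem:smooth} is a version of their result for relative perturbations.

The new step is the way the two ideas are joined.
After a perturbation of size $\sigma$, the componentwise condition number is at most $K=\operatorname{poly}(n)/\sigma$.
Entrywise error bounds for \eqref{eq:doubling} can still lose a factor $K$ at each of the $\log_2n$ levels.
Even a total loss of $K^2$ would limit the backward error to about $\sqrt u$.
We refine at every level and carry an entrywise bound on the \emph{residual} of each block inverse through the recursion.
This bound is exactly what makes the next refinement contract, and the next refinement restores it with the same constant.
Only one factor of $K$ ever appears, so $\sigma=\operatorname{poly}(n)\,u$ is enough.

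\subsection{Plan for paper}

Section~\ref{sec:background} fixes the model of computation and recalls the facts we need.
Section~\ref{sec:method} describes refined doubling and analyzes the perturbation.
Section~\ref{sec:stable} proves backward stability, and Section~\ref{sec:general} treats general matrices.
Section~\ref{sec:conclusions} lists open questions.

\subsection{Notation}

Absolute values of matrices and vectors, and inequalities between them, are entrywise.
We write $\norm{\cdot}$ for the Euclidean and spectral norms, $\norm{\cdot}_{\rm F}$ for the Frobenius norm, and $e_j$ for a standard basis vector.
The notation $\order(\cdot)$ hides only absolute constants.
Throughout, $n\ge2$ and
\[
  \ell\coloneqq\lceil\log_2n\rceil+4,\qquad\mu\coloneqq2\ell u.
\]

\section{Background}\label{sec:background}

\subsection{Parallel floating point computation}

We use the standard model \cite[\S2.2]{Hig02}.
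Each arithmetic operation returns the exact result times $1+\delta$ for some $|\delta|\le u$, and there is no overflow or underflow.
The inputs are floating point numbers.
We use no extended precision and no error-free transformations.
The \emph{work} of an algorithm is its number of operations, and its \emph{depth} is the length of the longest chain of operations each depending on the previous one.

Drawing a random number counts as one operation.
When an algorithm asks for $\xi$ uniform on $[-1,1]$, it receives a floating point number $\hat\xi\in[-1,1]$ with $|\hat\xi-\xi|\le u$.
This takes $\order(\log(1/u))$ random bits.
The rounding errors may depend on the random draws in any way.

All matrix products are formed by the usual formula, with each sum evaluated along a balanced binary tree.
Each term of a sum then passes through at most $\lceil\log_2n\rceil+1=\ell-3$ operations, which gives the following \cite[\S\S3.1, 4.2]{Hig02}.

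\begin{fact}[Matrix products]\label{fact:product}
A product $UV$ with inner dimension at most $n$ takes depth $\order(\log n)$, and
\[
  |\fl(UV)-UV|\le\big((1+u)^{\ell-3}-1\big)\,|U||V|.
\]
\end{fact}

\subsection{Backward error and residuals}

Backward errors can be read off from residuals \cite[Thms.~7.1 and 7.3]{Hig02}.

\begin{fact}[Oettli--Prager; Rigal--Gaches]\label{fact:backward}
Let $r=b-A\hat x$ and $\varepsilon\ge0$.
There is a matrix $\Delta A$ with $(A+\Delta A)\hat x=b$ and $|\Delta A|\le\varepsilon|A|$ if and only if $|r|\le\varepsilon|A||\hat x|$.
There is one with $(A+\Delta A)\hat x=b$ and $\norm{\Delta A}\le\varepsilon$ if and only if $\norm r\le\varepsilon\norm{\hat x}$.
\end{fact}

\section{Refined doubling}\label{sec:method}

\subsection{Description of method}

The lower left block in \eqref{eq:doubling} is the solution $Y$ of $L_{22}Y=-L_{21}L_{11}^{-1}$.
Plain doubling solves this equation with one multiplication by an approximate inverse $G\approx L_{22}^{-1}$.
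Algorithm~\ref{alg:main} instead takes $q$ steps of iterative refinement with $G$ as the inner solver.
For $q=1$ and $\sigma=0$, the two methods agree.

The algorithm works with a perturbed matrix.
We denote its exact value by $T$:
\[
  T_{aa}\coloneqq L_{aa},\qquad T_{ab}\coloneqq L_{ab}(1+\sigma\xi_{ab})\quad\text{for }a>b.
\]
The stored matrix $\hat T$ differs from $T$ by rounding errors.
We also put
\[
  X\coloneqq T^{-1},\qquad W\coloneqq|T||X|.
\]
Column $j$ of $W$ is the natural scale for the residual of column $j$ of a computed inverse.
These columns will serve as the weights in which we measure convergence.

\subsection{The effect of the perturbation}

\begin{lemma}[Componentwise conditioning]\label{lem:smooth}
Let $0<\sigma\le1/4$.
With probability at least $3/4$,
\begin{equation}\label{eq:K}
  |X|\,W=|X||T||X|\le K|X|\qquad\text{where }K\coloneqq9n^4\ell/\sigma.
\end{equation}
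\end{lemma}

\begin{proof}
For indices $j\le b<a\le i$, define
\[
  Z_{ijab}\coloneqq\frac{|X_{ia}T_{ab}X_{bj}|}{|X_{ij}|},
\]
with the conventions $0/0=0$ and $t/0=\infty$ for $t>0$.
For all other indices with $b<a$, the numerator vanishes because $X$ is lower triangular.

We first bound the tail of one $Z=Z_{ijab}$.
Condition on all the random variables except $\xi_{ab}$.
Let $X^0$ be the inverse of the matrix obtained from $T$ by setting entry $(a,b)$ to zero.
Since $X^0_{ba}=0$, the Sherman--Morrison formula reads
\[
  X=X^0-T_{ab}\,X^0e_ae_b^\top X^0.
\]
In particular, $X_{ia}=X^0_{ia}$ and $X_{bj}=X^0_{bj}$.
Hence $\alpha\coloneqq X^0_{ij}$ and $\beta\coloneqq X_{ia}L_{ab}X_{bj}$ do not depend on $\xi_{ab}$, and
\[
  Z=\frac{|\beta|(1+\sigma\xi_{ab})}{|\alpha-\beta(1+\sigma\xi_{ab})|}.
\]
If $\beta=0$, then $Z=0$.
Otherwise, $Z>t$ forces $|\alpha/\beta-1-\sigma\xi_{ab}|<2/t$, which confines $\xi_{ab}$ to an interval of length $4/(\sigma t)$.
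Therefore $\prob\{Z>t\}\le2/(\sigma t)$ for all $t>0$.

Now let $S$ be the sum of all the $Z_{ijab}$.
It has $\binom{n+2}{4}\le n^4/8$ terms.
Set $t_0\coloneqq4n^4\ell/\sigma$.
Integrating the tail bound gives
\[
  \expect\min\{Z,t_0\}\le\frac2\sigma\big(1+\ln(2n^4\ell)\big)\le\frac{8\ell}{\sigma}.
\]
By Markov's inequality and the subadditivity of $z\mapsto\min\{z,t_0\}$,
\[
  \prob\{S\ge t_0\}\le\frac{\expect\min\{S,t_0\}}{t_0}\le\frac{n^4}{8}\cdot\frac{8\ell}{\sigma t_0}=\frac14.
\]

Suppose that $S<t_0$.
Then $\sum_{a>b}|X_{ia}T_{ab}X_{bj}|\le t_0|X_{ij}|$ for all $i,j$.
For the diagonal terms, use the equation $T_{aa}X_{aj}=\delta_{aj}-\sum_{b<a}T_{ab}X_{bj}$ to get
\[
  \sum_a|X_{ia}T_{aa}X_{aj}|\le|X_{ij}|+\sum_{a>b}|X_{ia}T_{ab}X_{bj}|\le(1+t_0)|X_{ij}|.
\]
Adding the two bounds gives $|X||T||X|\le(1+2t_0)|X|\le K|X|$.
\end{proof}

\section{Refined doubling is backward stable}\label{sec:stable}

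\begin{theorem}[Refined doubling is backward stable]\label{thm:main}
Let $L\in\real^{n\times n}$ be nonsingular and lower triangular.
Let $\sigma\in(0,1/4]$ be a floating point number such that
\[
  \theta\coloneqq\frac{162\,n^4\ell^2u}{\sigma}\le\frac18,
  \qquad\text{and set}\qquad
  q\coloneqq\left\lceil\frac{\log(1/u)}{\log(1/\theta)}\right\rceil.
\]
Then Algorithm~\ref{alg:main} has depth $\order(q\log^2n)$ and work $\order(qn^3)$.
With probability at least $3/4$, its output satisfies
\begin{equation}\label{eq:main}
  |I-L\hat X|\le2\sigma\,|L||\hat X|.
\end{equation}
\end{theorem}

By Fact~\ref{fact:backward}, the bound \eqref{eq:main} says that each column of $\hat X$ has componentwise backward error at most $2\sigma$.
Two choices of $\sigma$ are worth recording.
\begin{itemize}
\item Taking $\theta\approx1/(8n)$ gives backward error $\order(n^5\log^2n\cdot u)$ in depth $\order(\log n\cdot\log(1/u))$.
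The hypothesis $\sigma\le1/4$ then asks only that $u$ be below an inverse polynomial in $n$.
\item Taking $\theta\approx u^\alpha$ for a fixed $\alpha\in(0,1)$ gives backward error $\order(n^4\log^2n\cdot u^{1-\alpha})$ in depth $\order(\alpha^{-1}\log^2n)$ and work $\order(\alpha^{-1}n^3)$.
\end{itemize}

We prove the theorem in Sections~\ref{sec:rounding}--\ref{sec:wrap}.
We assume throughout that the event \eqref{eq:K} occurs; the rest of the argument is deterministic.
The definitions give
\begin{equation}\label{eq:small}
  \tau\coloneqq\mu K=\frac\theta9\le\frac1{72},\qquad u\le\frac\mu8,\qquad\mu\le\frac{\sigma}{1000}.
\end{equation}

\subsection{The stored matrix}\label{sec:rounding}

Below the diagonal, $\hat T_{ab}=\fl(L_{ab}\cdot\fl(1+\fl(\sigma\hat\xi_{ab})))$.
We have $|\fl(\sigma\hat\xi_{ab})-\sigma\xi_{ab}|\le2\sigma u\le u/2$ and $1+\sigma\xi_{ab}\ge3/4$.
Thus $\hat T_{ab}$ equals $T_{ab}$ times three factors of the form $1+\delta$ with $|\delta|\le u$.
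Since $(1+u)^\ell-1\le\mu$, Fact~\ref{fact:product} gives
\begin{equation}\label{eq:products}
  |\fl(\hat Bv)-Bv|\le\mu|B||v|,\qquad|\fl(Gv)-Gv|\le\mu|G||v|.
\end{equation}
Here $B$ is any submatrix of $T$, $\hat B$ is the corresponding submatrix of $\hat T$, and $G$ and $v$ are any stored matrix and vector.
From now on, we compare all computed quantities with the exact matrix $T$.

\subsection{The invariant}

For an interval $\set I\subseteq\{1,\ldots,n\}$, write $T_{\set I}$, $X_{\set I}$, and $W_{\set I}$ for the principal submatrices indexed by $\set I$.
Taking such a submatrix commutes with products of lower triangular matrices.
Therefore
\begin{equation}\label{eq:block}
  X_{\set I}=T_{\set I}^{-1},\qquad W_{\set I}=|T_{\set I}||X_{\set I}|,\qquad|X_{\set I}|W_{\set I}\le K|X_{\set I}|.
\end{equation}

\begin{definition}[Good columns]
Let $j\in\set I$.
A vector $v$ indexed by $\set I$ is a \emph{good $j$th column on $\set I$} if
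\[
  |e_j-T_{\set I}v|\le4\mu\,W_{\set I}e_j.
\]
A matrix is a \emph{good inverse on $\set I$} if its $j$th column is good for every $j\in\set I$.
\end{definition}

Good columns are accurate in every entry.
Indeed, $v-X_{\set I}e_j=-X_{\set I}(e_j-T_{\set I}v)$, so \eqref{eq:small} and \eqref{eq:block} give
\begin{equation}\label{eq:forward}
  |v-X_{\set I}e_j|\le4\tau\,|X_{\set I}|e_j\le\tfrac1{18}|X_{\set I}|e_j.
\end{equation}

\subsection{Iteration for the residual}

Lines~\ref{line:res} and~\ref{line:upd} of Algorithm~\ref{alg:main} act on each column separately.
The next lemma shows that they extend a good column to a longer interval, with no loss in the constant.

\begin{lemma}[Extending a good column]\label{lem:extend}
Let $\set I$ be the union of consecutive intervals $\set I_1$ and $\set I_2$, of any lengths, and partition all matrices accordingly.
Let $j\in\set I_1$, let $f$ be a good $j$th column on $\set I_1$, and let $G$ be a good inverse on $\set I_2$.
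Starting from $y_0=0$, compute
\[
  \hat\rho_k=-\fl\left(\begin{bmatrix}\hat T_{21}&\hat T_{22}\end{bmatrix}\begin{bmatrix}f\\y_k\end{bmatrix}\right),
  \qquad\hat d_k=\fl(G\hat\rho_k),
  \qquad y_{k+1}=\fl(y_k+\hat d_k).
\]
Then the stacked vector $(f;y_q)$ is a good $j$th column on $\set I$.
\end{lemma}

\begin{proof}
Write $X_{\set I}e_j=(x_1;x_2)$ and $W_{\set I}e_j=(w_1;w_2)$, so that
\[
  w_2=|T_{21}||x_1|+|T_{22}||x_2|.
\]
The second block of the inequality $|X_{\set I}|W_{\set I}e_j\le K|X_{\set I}|e_j$ is
\begin{equation}\label{eq:weights}
  |X_{21}|w_1+|X_{22}|w_2\le K|x_2|.
\end{equation}
Dropping the first term and multiplying by $|T_{22}|$, we find
\begin{equation}\label{eq:contract}
  |T_{22}||X_{22}|w_2\le Kw_2.
\end{equation}

The exact residual of $(f;y_k)$ has the blocks
\[
  \rho'\coloneqq e_j-T_{11}f,\qquad\rho_k\coloneqq-T_{21}f-T_{22}y_k.
\]
By hypothesis $|\rho'|\le4\mu w_1$, so it remains to show that $|\rho_q|\le4\mu w_2$.
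We prove by induction that
\begin{equation}\label{eq:recurrence}
  |\rho_k|\le r_kw_2,\qquad\text{where}\quad r_0\coloneqq2,\quad r_{k+1}\coloneqq\theta r_k+\tfrac52\mu.
\end{equation}
The case $k=0$ holds because $|f|\le2|x_1|$ by \eqref{eq:forward}.
Assume that it holds for some $k$.

\emph{Size of the iterate.}
Multiplying the residual by $X_{\set I}$ shows that $y_k=x_2-X_{21}\rho'-X_{22}\rho_k$.
By \eqref{eq:weights},
\[
  |y_k|\le(1+4\tau+Kr_k)|x_2|\le(2+Kr_k)|x_2|.
\]
Consequently,
\begin{equation}\label{eq:size}
  \mu\big(|T_{21}||f|+|T_{22}||y_k|\big)\le\varphi\,w_2,
  \qquad\text{where }\varphi\coloneqq\mu(2+Kr_k)=2\mu+\tau r_k.
\end{equation}

\emph{Rounding errors.}
Define $g_1,g_2,g_3$ by
\[
  \hat\rho_k=\rho_k+g_1,\qquad\hat d_k=G\hat\rho_k+g_2,\qquad y_{k+1}=y_k+\hat d_k+g_3.
\]
Since $\rho_{k+1}=\rho_k-T_{22}(y_{k+1}-y_k)$, we have the exact identity
\begin{equation}\label{eq:identity}
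  \rho_{k+1}=(I-T_{22}G)\hat\rho_k-g_1-T_{22}g_2-T_{22}g_3.
\end{equation}
By \eqref{eq:products} and \eqref{eq:size}, $|g_1|\le\varphi w_2$.
Hence $|\hat\rho_k|\le(r_k+\varphi)w_2$.
Because $G$ is a good inverse, \eqref{eq:contract} gives
\[
  |(I-T_{22}G)\hat\rho_k|\le4\mu|T_{22}||X_{22}||\hat\rho_k|\le4\tau(r_k+\varphi)w_2.
\]
Also $|G|\le2|X_{22}|$ by \eqref{eq:forward}, so $|T_{22}||G||\hat\rho_k|\le2K(r_k+\varphi)w_2$.
Using \eqref{eq:products}, \eqref{eq:size}, and $u\le\mu/8$, we obtain
\begin{align*}
  |T_{22}g_2|&\le\mu|T_{22}||G||\hat\rho_k|\le2\tau(r_k+\varphi)w_2,\\
  |T_{22}g_3|&\le u|T_{22}||y_k|+u(1+\mu)|T_{22}||G||\hat\rho_k|\le\big(\tfrac18\varphi+\tau(r_k+\varphi)\big)w_2.
\end{align*}

\emph{The recurrence.}
Substituting these four bounds into \eqref{eq:identity} shows that $|\rho_{k+1}|$ is at most $w_2$ times
\[
  7\tau(r_k+\varphi)+\tfrac98\varphi
  =\big(7+7\tau+\tfrac98\big)\tau r_k+\big(14\tau+\tfrac94\big)\mu
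  \le9\tau r_k+\tfrac52\mu=r_{k+1}.
\]
This proves \eqref{eq:recurrence}.
Finally, $\theta\le1/8$ and $\theta^q\le u\le\mu/8$, so
\[
  r_q\le2\theta^q+\tfrac87\cdot\tfrac52\mu\le4\mu.\qedhere
\]
\end{proof}

\subsection{Wrapping up}\label{sec:wrap}

We claim that \textsc{Invert}$(\set I)$ returns a good inverse on $\set I$.
If $\set I=\{a\}$, then the residual is at most $u$ and $W_{\set I}=1$.
Otherwise, $F$ and $G$ are good inverses by induction.
The columns with $j\in\set I_1$ are good on $\set I$ by Lemma~\ref{lem:extend}.
For $j\in\set I_2$, the returned column, its residual, and $W_{\set I}e_j$ are obtained from their counterparts on $\set I_2$ by padding with zeros.
So these columns are good as well, which proves the claim.

Thus $|I-T\hat X|\le4\mu|T||X|$.
We have $|T-L|\le\sigma|L|$ by construction and $|X|\le\frac{18}{17}|\hat X|$ by \eqref{eq:forward}.
Hence
\[
  |I-L\hat X|\le\big(\sigma+4\mu(1+\sigma)\tfrac{18}{17}\big)|L||\hat X|\le2\sigma|L||\hat X|.
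\]
By Lemma~\ref{lem:smooth}, the event \eqref{eq:K} has probability at least $3/4$.

For the cost, a call on an interval of length $m$ performs $2q$ matrix products after its two recursive calls, which run in parallel.
These products take depth $\order(q\log n)$ and work $\order(qm^3)$.
Summing over the $\lceil\log_2n\rceil$ levels completes the proof of Theorem~\ref{thm:main}.\hfill$\square$

\subsection{Solving a system and checking the answer}

\begin{corollary}[Triangular systems]\label{cor:solve}
Let $\sigma$ and $q$ be as in Theorem~\ref{thm:main} for order $n+1$, and choose a block size $1\le s\le n+1$.
There is an algorithm for \eqref{eq:tri} with
\[
  \text{depth }\ \order\big(q\log n\cdot(n/s+\log n)\big)\qquad\text{and}\qquad\text{work }\ \order\big(q(n^2+ns^2)\big)
\]
that either reports failure or returns $\hat x$ such that
\[
  (L+\Delta L)\hat x=b\qquad\text{with}\qquad|\Delta L|\le11\sigma|L|.
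\]
It reports failure with probability at most $1/4$.
\end{corollary}

\begin{proof}
Form the matrix
\[
  L'=\begin{bmatrix}1&0\\-b&L\end{bmatrix},
\]
whose inverse has first column $(1;L^{-1}b)$.
Perturb $L'$ as in Algorithm~\ref{alg:main}, and assume that \eqref{eq:K} holds for it.
Cut the indices into consecutive intervals of length $s$, the last possibly shorter.
Call \textsc{Invert} on all of them in parallel, storing the reciprocal of the leading $1$ exactly.
This costs depth $\order(q\log^2n)$ and work $\order(qns^2)$.

We now have a good first column on the first interval.
Extend it by one interval at a time using Lemma~\ref{lem:extend}.
Each extension costs depth $\order(q\log n)$ and work $\order(qns)$.
The result is a good first column $(1;\hat x)$ on the whole index set.

Put $r=b-L\hat x$ and $w=|L||\hat x|$.
The calculation in Section~\ref{sec:wrap} gives $|r|\le2\sigma(|b|+w)$.
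Since $|b|\le w+|r|$ and $\sigma\le1/4$, it follows that $|r|\le8\sigma w$.

The algorithm returns $\hat x$ if $|\fl(b-L\hat x)|\le\fl(10\sigma|L||\hat x|)$, and it reports failure otherwise.
The left side of this test has error at most $\mu(|b|+w)\le\mu(2w+|r|)$.
The right side has relative error at most $\mu$.
Because $\mu\le\sigma/1000$, the test passes whenever $|r|\le8\sigma w$.
For the same reason, a pass implies $|r|\le11\sigma w$, whether or not \eqref{eq:K} holds.
Fact~\ref{fact:backward} completes the proof.
\end{proof}

The choice $s=n+1$ gives depth $\order(q\log^2n)$ and answers the second part of Question~\ref{q:main}.
The choice $s\approx\sqrt n$ gives depth $\order(q\sqrt n\log n)$ with $\order(q)$ times the work of substitution.
Running $\lceil\log_4(1/\delta)\rceil$ independent copies side by side lowers the failure probability to $\delta$ with the same error bound.
Note also that $\Delta L$ vanishes wherever $L$ does.
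For a three-term recurrence such as a Sturm sequence, the output therefore solves a three-term recurrence whose coefficients have small relative errors.

\section{General linear systems}\label{sec:general}

We turn to a system $Ax=b$ with no structure.
Here we perturb $A$, use a Newton--Schulz iteration to build a preconditioner $P$ for which $AP$ is well conditioned, and refine.
The last stage is the iteration of \cite{Epp24}, with $P$ in place of the inverse triangular factor of the sketch.
Rounding errors in Newton-type iterations have been studied in \cite{SS74,PS91}, and refinement with a given preconditioner in \cite{EGN25}.
The point of this section is to obtain a bound that holds for every $A$.

Scaling $A\ne0$ and $b$ by a power of two, we may assume that $1/8\le\norm A_{\rm F}\le1/2$.

\begin{algorithm}[t]
\caption{Parallel solver for general systems}\label{alg:general}
\begin{algorithmic}[1]
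\Require $A\in\real^{n\times n}$ with $1/8\le\norm A_{\rm F}\le1/2$, $b\in\real^n$, perturbation level $\sigma$, iteration count $q$
\Ensure Approximate solution $x_q$
\State $\hat M\gets A+(\sigma/n)\Xi$ \Comment{Entries of $\Xi$ iid uniform on $[-1,1]$}
\State $s\gets\sigma/(4n^4)$, \ $J\gets\max\{j:(3/2)^js\le1/2\}$
\State $P_0\gets I$, \ $\hat Y_0\gets\hat M$, \ $x_0\gets0$
\For{$j=0,1,\ldots,J-1$}
  \State $P_{j+1}\gets P_j\big((3I-\hat Y_j^\top\hat Y_j)/2\big)$, \ $\hat Y_{j+1}\gets\hat MP_{j+1}$
\EndFor
\For{$k=0,1,\ldots,q-1$}
  \State $x_{k+1}\gets x_k+P_J\big(\hat Y_J^\top(b-\hat Mx_k)\big)$
\EndFor
\end{algorithmic}
\end{algorithm}

\begin{theorem}[General systems]\label{thm:general}
There is an absolute constant $C$ with the following property.
Suppose that $\sigma\coloneqq Cn^5\ell u\le1/2$, and set $q\coloneqq\lceil20\ln(1/u)\rceil$.
Then Algorithm~\ref{alg:general} has depth $\order(\log n\cdot\log(1/u))$ and work $\order(n^3\log(1/u))$.
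With probability at least $3/4$, its output satisfies
\[
  (A+\Delta A)x_q=b\qquad\text{with}\qquad\norm{\Delta A}\le16\sigma\norm A_{\rm F}.
\]
\end{theorem}

The cost bounds hold because $J=\order(\log(1/u))$.
For the error bound, let $M\coloneqq A+(\sigma/n)\Xi$ exactly, so that $\norm M\le1$ and $\norm{\hat M-M}=\order(u)$.
Put $\nu\coloneqq n\ell u$.
By Fact~\ref{fact:product}, a computed product $UV$ has error $\order(\nu)\norm U\norm V$.
The ratio $\nu/s=4/C$ can be made as small as we need, and none of the implied constants below depends on $C$.

\subsection{The smallest singular value}

The matrix $M$ is almost surely nonsingular.
Fix $i,j$ and condition on all entries of $\Xi$ except $\Xi_{ji}$.
By Cramer's rule, $(M^{-1})_{ij}$ is either zero or of the form $1/(\alpha+\sigma\Xi_{ji}/n)$ with $\alpha$ fixed.
So its absolute value exceeds $t$ with probability at most $n/(\sigma t)$.
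Take $t=4n^3/\sigma$ and apply a union bound.
With probability at least $3/4$,
\begin{equation}\label{eq:smin}
  \norm{M^{-1}}\le nt=1/s.
\end{equation}
We assume \eqref{eq:smin} from now on.

\subsection{The computed preconditioner}

\begin{lemma}[Quality of the preconditioner]\label{lem:precond}
If $C$ is large enough, then $\norm{P_J}\le1/s$ and the singular values of $MP_J$ lie in $[0.3,1.01]$.
\end{lemma}

\begin{proof}
Let $Y_j\coloneqq MP_j$ and $N_j\coloneqq(3I-Y_j^\top Y_j)/2$, both formed exactly from the computed $P_j$.
Set $\eta_{-1}\coloneqq0$ and $\eta_j\coloneqq C'\nu(3/2)^j$ for $j\ge0$, where $C'$ is an absolute constant fixed below.
Then $\sum_{j<J}\eta_j\le C'\nu/s$, which is at most $0.01$ once $C$ is large compared with $C'$.
We show by induction that, for $j\le J$,
\begin{equation}\label{eq:hyp}
  \norm{P_j}\le2(3/2)^j,\qquad\norm{P_j^{-1}}\le2,\qquad\norm{Y_j}\le1+\eta_{j-1}.
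\end{equation}

These bounds hold for $j=0$.
Assume them up to some $j<J$.
The eigenvalues of $N_j$ then lie in $[1-2\eta_{j-1},3/2]$.
The error in $\hat Y_j$ is $\order(\nu(3/2)^j)$, and hence so is the error in the computed factor $\hat N_j$.
Moreover, $P_{j+1}=P_j\hat N_j+E_j$ with $\norm{E_j}=\order(\nu(3/2)^j)$.
Therefore
\[
  P_{j+1}=P_jN_j(I+F_j),\qquad F_j\coloneqq N_j^{-1}\big(\hat N_j-N_j+P_j^{-1}E_j\big),
\]
and $\norm{F_j}\le\eta_j$ for a suitable absolute constant $C'$.
Multiplying these relations over all steps so far gives
\[
  \norm{P_{j+1}}\le e^{0.01}(3/2)^{j+1},\qquad\sigma_{\min}(P_{j+1})\ge0.97.
\]
Next, $Y_{j+1}=Y_jN_j(I+F_j)$.
The singular values of $Y_jN_j$ are the images of those of $Y_j$ under $g(y)=y(3-y^2)/2$.
Since $0\le g\le1$ on $[0,1.01]$, we get $\norm{Y_{j+1}}\le1+\eta_j$.
This proves \eqref{eq:hyp}, and with it both upper bounds in the lemma.

For the lower bound, put $z_j\coloneqq(3/2)^js\le1/2$ and
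\[
  m_j\coloneqq z_j\prod_{i<j}(1-z_i^2/3)(1-\eta_i)\le z_j.
\]
By \eqref{eq:smin}, $\sigma_{\min}(Y_0)\ge m_0$.
The function $g$ is concave, and $g(1.01)>g(1/2)\ge g(m_j)$.
So its minimum on $[m_j,1.01]$ is $g(m_j)\ge\frac32m_j(1-z_j^2/3)$.
By induction, $\sigma_{\min}(Y_j)\ge m_j$ for all $j\le J$.
Finally, $z_J>1/3$ and $\sum_{i<J}z_i^2\le\frac45z_J^2\le\frac15$, whence
\[
  m_J\ge\tfrac13\big(1-\tfrac1{15}-0.01\big)>0.3.\qedhere
\]
\end{proof}

\subsection{Refinement}

Write $P=P_J$, $Y=MP$, $x=M^{-1}b$, and $r_k=b-Mx_k$.
Then $\norm b\le\norm x$ and $\norm{x_k-x}\le\norm{r_k}/s$.
The computed residual is $\hat r_k=r_k+g_1$, where
\[
  \norm{g_1}=\order(\nu)(\norm b+\norm{x_k})=\order(\nu)\norm x+\order(\nu/s)\norm{r_k}.
\]
By Lemma~\ref{lem:precond}, $\norm P\le1/s$ and $\norm{\hat Y_J-Y}=\order(\nu/s)$.
The update therefore has the form
\[
  x_{k+1}=x_k+P(Y^\top\hat r_k+g_2)+g_3,
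\]
where $g_3$ collects the errors in the product with $P$ and in the final addition, and
\[
  \norm{g_2}=\order(\nu/s)\norm{\hat r_k},\qquad\norm{g_3}=\order(\nu/s)\norm{\hat r_k}+\order(\nu)\norm{x_k}.
\]
It follows that
\[
  r_{k+1}=(I-YY^\top)\hat r_k-g_1-Yg_2-Mg_3.
\]
Lemma~\ref{lem:precond} gives $\norm{I-YY^\top}\le0.91$.
For $C$ large enough, we conclude that
\[
  \norm{r_{k+1}}\le\big(0.91+\order(\nu/s)\big)\norm{r_k}+\order(\nu)\norm x\le0.95\norm{r_k}+\order(\nu)\norm x.
\]
Since $r_0=b$ and $0.95^q\le u$, we have $\norm{r_q}=\order(\nu)\norm x$.
Increasing $C$ if necessary, this gives first $\norm{x_q-x}\le\norm x/2$ and then $\norm{r_q}\le\sigma\norm{x_q}$.
As $\norm{M-A}\le\sigma$,
\[
  \norm{b-Ax_q}\le2\sigma\norm{x_q}\le16\sigma\norm A_{\rm F}\norm{x_q}.
\]
Fact~\ref{fact:backward} completes the proof of Theorem~\ref{thm:general}.\hfill$\square$

\section{Conclusions}\label{sec:conclusions}

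Linear systems can be solved backward stably, in working precision and with no restriction on the condition number, in depth $\order(\log n\cdot\log(1/u))$.
For triangular systems, the guarantee is componentwise, as it is for substitution.
The price is a larger polynomial in the error bound.
In double precision, the hypotheses of Theorem~\ref{thm:main} hold only for $n$ up to a few hundred.
Most of this polynomial comes from summing over all index quadruples in Lemma~\ref{lem:smooth}, and we have not tried to reduce it.

Several questions remain:
\begin{itemize}
\item Can a deterministic algorithm achieve the same guarantees?
\item Is backward error $\operatorname{poly}(n)\,u$ attainable in depth $\order(\log^2n)$ uniformly in $u$?
\item For banded triangular systems, can \eqref{eq:cbs} be attained in polylogarithmic depth with nearly linear work?
\item Is there a componentwise backward stable solver of polylogarithmic depth for general matrices?
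\end{itemize}

\end{document}
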